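\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\dR}{\mathbb R}
\newcommand{\dS}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\fra}{\mathfrak a}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}

\title[The Choi--Wang estimate for stationary varifolds]{Laplacians on singular minimal
hypersurfaces and the Choi--Wang estimate for arbitrary stationary varifolds}
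\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Choi and Wang the first positive eigenvalue of a smooth closed embedded minimal
hypersurface in a closed manifold with $\Ric\ge K>0$ is at least $K/2$. We show that no regularity
is needed for this estimate: it holds, with the same constant, for every stationary varifold of
codimension one. This includes singular min-max hypersurfaces, soap films with junctions, and
self-intersecting hypersurfaces with arbitrary multiplicities. The proof uses the Lichnerowicz heat
flow to replace the varifold by an elliptic operator on the ambient manifold which satisfies the
Cordes condition. The same bound is obtained for weighted manifolds, for singular self-shrinkers,
and for the energy densities of solutions of the Allen--Cahn equation.
\end{abstract}

\maketitle

\section{Introduction}

Lower bounds for the first positive eigenvalue $\lambda_1$ of the Laplacian on a minimal
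hypersurface are a basic source of area estimates and compactness theorems. Choi and Wang
\cite{CW83} proved that a smooth closed embedded minimal hypersurface in a closed manifold $M$ with
$\Ric\ge K>0$ satisfies $\lambda_1\ge K/2$; their orientability assumption was removed in
\cite{CS85}. For the unit sphere $\dS^{n+1}$, where $K=n$, Yau \cite[Problem~100]{Y82} conjectured
that $\lambda_1=n$. We refer to \cite{CS09,TY13} for classes of hypersurfaces for which this has
been verified, to \cite{DSS24} for an improvement of the bound $n/2$ which depends on the second
fundamental form, and to \cite{BT24,CMZ14,DX13} for weighted manifolds and self-shrinkers.

These results concern smooth embedded hypersurfaces, whereas variational problems produce singular
ones. Min-max hypersurfaces are only known to be smooth outside a set of codimension seven
\cite{P81,SS81}, soap films have triple junctions and tetrahedral points \cite{T76}, and little is
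known about the singular set of a general stationary varifold. This paper addresses the question
whether the Choi--Wang estimate remains true for such objects. To formulate it, let $\dim M=n+1$
and let $V$ be a varifold of codimension one, that is, a finite measure on the set of pairs
$(x,\pm\nu)$, where $x\in M$ and $\nu$ is a unit vector at $x$, regarded as the normal of a tangent
hyperplane. The Dirichlet energy of $V$ is the quadratic form
\[
\fra_V[f]=\int\big(|\nabla f|^2-\langle\nabla f,\nu\rangle^2\big)\,dV,\qquad f\in C^\infty(M).
\]
For stationary $V$ this form is closable and gives rise to a self-adjoint Laplacian $-\Delta_V$.
On a smooth embedded hypersurface this is the Laplace--Beltrami operator, and on a soap film it
couples the sheets through continuity at the junctions.

The question is answered in Theorem~\ref{thm:main}. If $\Ric\ge K>0$ then \emph{every} stationary
varifold of codimension one satisfies
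\begin{equation}\label{intro}
\fra_V[f]\ge\frac K2\,\min_{a\in\dR}\int(f-a)^2\,dV,\qquad f\in C^\infty(M).
\end{equation}
We do not assume rectifiability, stability, or any bound on the density, the mass or the singular
set. Example~\ref{ex:sphere} shows that in $\dS^{n+1}$ the inequality determines the spectral gap
of each such varifold up to a factor two, and Example~\ref{ex:codim} shows that no positive bound
exists in any higher codimension. We emphasize that the constant $K/2$ is not improved here; in
particular, Yau's conjecture is not proved.

To our knowledge no bound depending on $K$ alone was previously available in this generality, or
even for soap films. The closest results of which we are aware are the local Poincar\'e inequality
of Bombieri and Giusti \cite{BG72} for area-minimizing boundaries, and Menne's inequalities with
several medians \cite{M16}, which require density bounds. For the codimension one skeleton of the
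normal fan of a convex polytope, intersected with $\dS^{n+1}$ and weighted by the edge lengths, the
gap $n$ is a form of the Alexandrov--Fenchel inequality; cf.\ \cite{SvH19}. The stability operator
of singular minimal hypersurfaces in spheres is treated in \cite{Z18}. Of course \eqref{intro}
passes to varifold limits of smooth closed embedded minimal hypersurfaces, but a triple junction of
multiplicity one never occurs in such a limit \cite{W09}.

The argument of Choi and Wang applies Reilly's formula \cite{R77} on one of the two sides of the
hypersurface. A general varifold has no sides and no second fundamental form, and we proceed
differently. Its Laplacian is formally $\Delta f-\langle S,\nabla^2f\rangle$ with
$S=\nu\otimes\nu$, and the Hilbert--Schmidt norm of $S$ equals one. This is the borderline case of
the condition $|S|<1$ from the theory of elliptic equations in non-divergence form, due to Cordes
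\cite{C56} and Talenti \cite{T65}, and their integration by parts yields the constant $K/2$ for
smooth coefficients. The main step is a regularization which is compatible with this estimate. We
apply the heat flow of the Lichnerowicz Laplacian \cite{L61} to $V$. After time $t$ positivity of
the Ricci curvature gives $|S|\le1-Kt$, while stationarity is violated by a drift of size $O(t)$.
The resulting error is the square of the drift divided by $1-|S|^2$, and it disappears as $t\to0$.

Section~\ref{sec:prelim} collects the necessary facts on weighted manifolds, varifolds and heat
semigroups; a weight is included throughout since it causes no extra work. In
Section~\ref{sec:main} we define $-\Delta_V$, prove \eqref{intro} and give examples.
Section~\ref{sec:appl} deals with soap films, hypersurfaces with a small singular set, pairs of
hypersurfaces, diffuse interfaces and self-shrinkers. A commutator computation is deferred to the
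appendix.

\section{Preliminaries}\label{sec:prelim}

In this section we fix the notation and recall the standard tools which are used later. All
functions are real-valued.

\subsection{Weighted manifolds}

Let $M$ be a Riemannian manifold of dimension $n+1$, $n\ge1$, and let $\phi\in C^\infty(M)$.
Two-tensors are identified with endomorphisms of $TM$, and for them $\langle\cdot,\cdot\rangle$ and
$|\cdot|$ always denote the \emph{Hilbert--Schmidt} product and norm. For a vector field $X$ we
write $\nabla X$ for the endomorphism $Y\mapsto\nabla_YX$. We set
\begin{gather*}
dm=e^{-\phi}d{\rm vol},\qquad \dv_\phi X=\dv X-\langle\nabla\phi,X\rangle,\\
\Delta_\phi={\rm tr}\,\nabla^2-\nabla_{\nabla\phi},\qquad \Ric_\phi=\Ric+\nabla^2\phi ,
\end{gather*}
where $\Delta_\phi$ acts on tensors of any type. The norm of $L^2(m)$ is denoted by $\|\cdot\|$.
Except in Section~\ref{ssec:gauss} we work under the following assumption; the case discussed in
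the introduction is $\phi=0$.

\begin{hyp}\label{hyp}
The manifold $M$ is closed and connected, and $\Ric_\phi\ge K$ holds with a constant $K>0$.
\end{hyp}

Bochner's formula reads
\begin{equation}\label{bochner0}
\nabla\Delta_\phi h=\Delta_\phi\nabla h-\Ric_\phi\nabla h .
\end{equation}
If $\Ric_\phi\ge K$ then multiplication by $\nabla h$ and integration give
\begin{equation}\label{bochner}
\|\Delta_\phi h\|^2\ge\|\nabla^2h\|^2+K\|\nabla h\|^2,\qquad h\in C_0^\infty(M).
\end{equation}

\subsection{Stationary varifolds}

A general reference for varifolds is \cite{S83}. We describe a hyperplane in $T_xM$ by its unit
normals $\pm\nu$ and denote the bundle of all pairs $(x,\pm\nu)$ by $G$. Functions on $M$ are also
regarded as functions on $G$.

\begin{dfn}\label{dfn:var}
A varifold of codimension one is a non-zero Radon measure $V$ on $G$. We put $\mu_V=e^{-\phi}V$
and call $V$ stationary (with respect to the weight $e^{-\phi}$) if
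\begin{equation}\label{stat}
\int\big(\dv_\phi X-\langle\nabla_\nu X,\nu\rangle\big)\,d\mu_V=0
\end{equation}
holds for all smooth compactly supported vector fields $X$.
\end{dfn}

The left hand side of \eqref{stat} is the first variation of the weighted mass $\mu_V(G)$. We
denote by $\supp V\subset M$ and $L^2(V)$ the support and the $L^2$-space of the projection of
$\mu_V$ to $M$, and we set
\[
\Var_V f=\min_{a\in\dR}\int(f-a)^2d\mu_V
=\int f^2d\mu_V-\frac1{\mu_V(G)}\Big(\int f\,d\mu_V\Big)^2 .
\]
The varifold is \emph{rectifiable} if it is given by integration over a countably $n$-rectifiable
set $\Sigma$ with respect to the Hausdorff measure $\cH^n$ and a positive multiplicity function,
$\nu$ being the approximate normal of $\Sigma$.

\subsection{Heat semigroups on tensors}\label{ssec:heat}

Let $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ be the curvature tensor and let $\{e_k\}$ be an
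orthonormal basis of $T_xM$. For an endomorphism $H$ of $T_xM$ we define
\begin{equation}\label{defR}
(\cR H)Y=H\Ric_\phi Y+\Ric_\phi HY+2\sum_kR(e_k,Y)He_k .
\end{equation}
By the symmetries of $R$ the map $\cR$ is self-adjoint and preserves symmetric endomorphisms, hence
also skew-symmetric ones. Since $R(\nu,\nu)=0$, every unit vector $\nu$ satisfies
\begin{equation}\label{rankone}
\langle\cR(\nu\otimes\nu),\nu\otimes\nu\rangle=2\langle\Ric_\phi\nu,\nu\rangle\ge2K .
\end{equation}
Consider the operators
\[
\square_1=\Delta_\phi-\Ric_\phi\quad\text{on vector fields},\qquad
\square_2=\Delta_\phi-\cR\quad\text{on endomorphism fields}.
\]
For $\phi=0$ these are, up to sign, the Hodge and the Lichnerowicz Laplacian. Under
Hypothesis~\ref{hyp} they are elliptic and essentially self-adjoint with respect to $m$. The
semigroups $P_t=e^{t\Delta_\phi}$ on functions, $e^{t\square_1}$ and $e^{t\square_2}$ have smooth
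kernels for $t>0$, the kernel of $P_t$ is positive, and smooth initial data give solutions which
are smooth up to $t=0$. Taking adjoints in \eqref{bochner0} we find
$\dv_\phi\square_1=\Delta_\phi\dv_\phi$, so that
\begin{equation}\label{comm1}
\dv_\phi e^{t\square_1}X=P_t\dv_\phi X .
\end{equation}
We also need the identity
\begin{equation}\label{comm2}
\square_2\nabla X=\nabla\square_1X+\cE X,
\end{equation}
where $\cE$ is a smooth bundle map; the point is that $\cE X$ contains no derivatives of $X$. For
$\phi=0$ this goes back to \cite{L61}. A proof is given in the appendix. From now on $c>0$ is a
fixed bound for the pointwise operator norms of $\Ric_\phi$, $\cR$ and $\cE$.

The next lemma is the usual domination of semigroups by Kato's inequality; cf.\ \cite{HSU77}.

\begin{lem}\label{lem:dom}
Assume Hypothesis~\ref{hyp}. Smooth vector fields $X$ and smooth endomorphism fields $H$ satisfy
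\[
|e^{t\square_1}X|\le e^{ct}P_t|X|\quad\text{and}\quad|e^{t\square_2}H|\le e^{ct}P_t|H|,\qquad t\ge0.
\]
\end{lem}

\begin{proof}
Put $H_t=e^{t\square_2}H$ and $u=(|H_t|^2+\varepsilon^2)^{1/2}$ with $\varepsilon>0$. As
$|\nabla u|\le|\nabla H_t|$ we have
\[
u\,(\partial_t-\Delta_\phi)u=|\nabla u|^2-|\nabla H_t|^2-\langle\cR H_t,H_t\rangle\le cu^2 .
\]
The maximum principle gives $u\le e^{ct}P_t(|H|^2+\varepsilon^2)^{1/2}$, and we let
$\varepsilon\to0$. The proof for $X$ is identical.
\end{proof}

\section{The spectral gap of a stationary varifold}\label{sec:main}

In this section we introduce the operator $-\Delta_V$ and prove the main theorem. The estimate is
first derived for smooth elliptic operators on $M$ and is then transferred to varifolds.

\subsection{Definition of the Laplacian via its quadratic form}

Assume Hypothesis~\ref{hyp} and let $V$ be a stationary varifold of codimension one. For
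$f,h\in C^\infty(M)$ define
\begin{equation}\label{form}
\fra_V[f,h]=\int\big(\langle\nabla f,\nabla h\rangle
-\langle\nabla f,\nu\rangle\langle\nabla h,\nu\rangle\big)\,d\mu_V,\qquad\fra_V[f]=\fra_V[f,f].
\end{equation}

\begin{prop}\label{prop:closable}
The form $\fra_V$ is a well defined, densely defined, non-negative and closable form in $L^2(V)$.
\end{prop}

\begin{proof}
Non-negativity and density are clear. The choice $X=h\nabla f$ in \eqref{stat} gives
\[
\fra_V[f,h]=-\int h\,\big(\Delta_\phi f-\langle\nu\otimes\nu,\nabla^2f\rangle\big)\,d\mu_V ,
\]
and hence $|\fra_V[f,h]|\le C_f\|h\|_{L^2(V)}$. By symmetry $\fra_V[f,h]$ depends only on the
classes of $f$ and $h$ in $L^2(V)$. If $f_k\to0$ in $L^2(V)$ and $\fra_V[f_k-f_l]\to0$ as
$k,l\to\infty$, then
\[
\fra_V[f_k]=\lim_{l\to\infty}\fra_V[f_k,f_k-f_l]
\le\fra_V[f_k]^{1/2}\limsup_{l\to\infty}\fra_V[f_k-f_l]^{1/2},
\]
which implies $\fra_V[f_k]\to0$.
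\end{proof}

We keep the symbol $\fra_V$ for the closure.

\begin{dfn}
The non-negative self-adjoint operator $-\Delta_V$ in $L^2(V)$ which corresponds to the closed form
$\fra_V$ is called the Laplacian of $V$.
\end{dfn}

\subsection{Operators satisfying the Cordes condition}

For a smooth field $S$ of symmetric endomorphisms we write
\[
L_Sh=\Delta_\phi h-\langle S,\nabla^2h\rangle .
\]
The following lemma is the computation of Cordes and Talenti \cite{C56,T65} with the curvature term
retained. Compactness of $M$ is not needed here. Note that all norms refer to the ambient measure
$m$.

\begin{lem}\label{lem:cordes}
Let $\Ric_\phi\ge K>0$ and $|S|\le\theta<1$ on $M$. Then for all $\lambda\in\dR$ and
$h\in C_0^\infty(M)$ the following holds.
\begin{itemize}\setlength{\itemsep}{1ex}
\item[{\rm (i)}] $(K-2\lambda)\|\nabla h\|^2\le(1-\theta^2)^{-1}\|L_Sh+\lambda h\|^2$;
\item[{\rm (ii)}] $\|\Delta_\phi h\|\le(1-\theta)^{-1}\|L_Sh\|$.
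\end{itemize}
\end{lem}

\begin{proof}
(i) Let $r=L_Sh+\lambda h$. The Cauchy--Schwarz inequality gives the pointwise bound
\[
(\Delta_\phi h+\lambda h)^2\le\big(\theta|\nabla^2h|+|r|\big)^2
\le|\nabla^2h|^2+\frac{r^2}{1-\theta^2}.
\]
On the other hand, by \eqref{bochner},
\[
\|\Delta_\phi h+\lambda h\|^2=\|\Delta_\phi h\|^2-2\lambda\|\nabla h\|^2+\lambda^2\|h\|^2
\ge\|\nabla^2h\|^2+(K-2\lambda)\|\nabla h\|^2 .
\]
The two inequalities together prove (i).

(ii) By \eqref{bochner} we have
$\|\Delta_\phi h\|\le\|L_Sh\|+\theta\|\nabla^2h\|\le\|L_Sh\|+\theta\|\Delta_\phi h\|$.
\end{proof}

Condition \eqref{almost} in the next proposition is a smooth and approximate version of
\eqref{stat}. It is essential that the conclusion involves no bounds on $\rho$ or on derivatives of
the coefficients.

\begin{prop}\label{prop:smooth}
Assume Hypothesis~\ref{hyp}. Let $\rho>0$ be a smooth function, let $S$ be a smooth field of
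symmetric endomorphisms with $|S|\le\theta<1$, and let $b$ be a smooth vector field with
$|b|\le\beta$. Suppose that
\begin{equation}\label{almost}
\int\big(\dv_\phi X-\langle S,\nabla X\rangle+\langle b,X\rangle\big)\rho\,dm=0
\end{equation}
for all smooth vector fields $X$. Then every $f\in C^\infty(M)$ satisfies
\[
\int\big\langle(I-S)\nabla f,\nabla f\big\rangle\rho\,dm
\ge\frac12\Big(K-\frac{\beta^2}{1-\theta^2}\Big)\min_{a\in\dR}\int(f-a)^2\rho\,dm .
\]
\end{prop}

\begin{proof}
Inserting $X=h\nabla f$ in \eqref{almost} we obtain
\begin{equation}\label{green}
\int\big\langle(I-S)\nabla f,\nabla h\big\rangle\rho\,dm
=-\int h\,\big(L_Sf+\langle b,\nabla f\rangle\big)\rho\,dm .
\end{equation}
Thus $L_S+\nabla_b$ is symmetric in $L^2(\rho m)$. It has smooth coefficients and it is elliptic
because $I-S\ge(1-\theta)I$. Since $M$ is closed and connected, the best constant in the asserted
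inequality is the first positive eigenvalue $\lambda$ of $-(L_S+\nabla_b)$, and there is a smooth
non-constant eigenfunction $h$. We have $|L_Sh+\lambda h|\le\beta|\nabla h|$, and
Lemma~\ref{lem:cordes}\,(i) yields $K-2\lambda\le\beta^2/(1-\theta^2)$.
\end{proof}

\subsection{Regularization of a varifold}\label{ssec:reg}

Assume Hypothesis~\ref{hyp} and let $V$ be a varifold of codimension one. For $t>0$ we define a
function $\rho_t$ and an endomorphism field $B_t$ by requiring that
\begin{equation}\label{reg}
\int\rho_th\,dm=\int P_th\,d\mu_V,\qquad
\int\langle B_t,H\rangle\,dm=\int\big\langle e^{t\square_2}H,\nu\otimes\nu\big\rangle\,d\mu_V
\end{equation}
for all smooth $h$ and $H$. Both are obtained by integrating a heat kernel against $\mu_V$, so they
are smooth and $\rho_t>0$. The field $B_t$ is symmetric, since $e^{t\square_2}$ preserves
skew-symmetric fields. Integration by parts shows that there is a unique smooth vector field $Z_t$
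such that
\begin{equation}\label{defZ}
\int\big(\rho_t\dv_\phi X-\langle B_t,\nabla X\rangle+\langle Z_t,X\rangle\big)\,dm=0
\end{equation}
for all smooth $X$.

We first show that the flow produces a strict Cordes condition. The argument is a maximum principle
for tensors in the manner of Hamilton \cite{H82}. Although $\cR$ contains the full curvature
tensor, only the sign of its restriction \eqref{rankone} to rank one tensors matters for small
times.

\begin{lem}\label{lem:margin}
There exists $t_0\in(0,1/K)$, depending only on $K$ and $c$, such that
\[
|B_t|\le(1-Kt)\rho_t,\qquad 0<t\le t_0 .
\]
\end{lem}

\begin{proof}
Choose $t_0\in(0,1/K)$ so small that
\[
\omega(t):=K-2K(1-Kt)+c\big(e^{2ct}-(1-Kt)^2\big)^{1/2}<0,\qquad 0\le t\le t_0 ;
\]
this is possible since $\omega(0)=-K$.

\smallskip\noindent{\bf Step I.}
Let $H$ be a smooth endomorphism field and let $h$ be a smooth function with $h>|H|$. Put
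$H_t=e^{t\square_2}H$ and $h_t=P_th>0$. We claim that the function
\[
F(x,\nu,t)=\big\langle H_t(x),\nu\otimes\nu\big\rangle-(1-Kt)h_t(x)
\]
is negative on $G\times[0,t_0]$. This is true for $t=0$. If the claim fails, then by compactness of
$G$ there are a first time $t\in(0,t_0]$ and a point $(x,\pm\nu)$ at which $F=0$. Extend $\nu$ to a
neighbourhood of $x$ by parallel transport along the geodesics issuing from $x$. This gives a unit
vector field with $\nabla\nu=0$ and $\Delta_\phi\nu=0$ at $x$. Evaluated on this field, $F$ has a
spatial maximum at $x$ and $\partial_tF\ge0$ there. Therefore, at $(x,t)$,
\begin{equation}\label{touch}
0\le(\partial_t-\Delta_\phi)F=Kh_t-\big\langle\cR H_t,\nu\otimes\nu\big\rangle .
\end{equation}
Since $F=0$ at this point, we have the orthogonal decomposition
\[
H_t=(1-Kt)h_t\,\nu\otimes\nu+H',\qquad\langle H',\nu\otimes\nu\rangle=0 .
\]
Lemma~\ref{lem:dom} gives $|H_t|\le e^{ct}h_t$, and hence
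$|H'|^2\le\big(e^{2ct}-(1-Kt)^2\big)h_t^2$. By \eqref{rankone},
\[
Kh_t-\big\langle\cR H_t,\nu\otimes\nu\big\rangle
\le Kh_t-2K(1-Kt)h_t+c|H'|\le\omega(t)h_t<0 ,
\]
which contradicts \eqref{touch}.

\smallskip\noindent{\bf Step II.}
We integrate the inequality $F<0$ with respect to $\mu_V$ and let $h$ tend uniformly to $|H|$. In
view of \eqref{reg} this gives
\[
\int\langle B_t,H\rangle\,dm\le(1-Kt)\int\rho_t|H|\,dm .
\]
Taking $H=\psi B_t$ with an arbitrary smooth $\psi\ge0$ we conclude that
$|B_t|^2\le(1-Kt)\rho_t|B_t|$ everywhere.
\end{proof}

Next we estimate the loss of stationarity. A bound of the order of the smoothing length $\sqrt t$
would not be sufficient for our purposes.

\begin{lem}\label{lem:drift}
If $V$ is stationary then $|Z_t|\le cte^{ct}\rho_t$ for all $t>0$.
\end{lem}

\begin{proof}
Let $X$ be a smooth vector field and put $X_s=e^{s\square_1}X$. From \eqref{defZ}, \eqref{reg},
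\eqref{comm1}, and \eqref{stat} applied to $X_t$, we get
\begin{equation}\label{Zt}
\begin{split}
\int\langle Z_t,X\rangle\,dm
&=\int\Big(\big\langle e^{t\square_2}\nabla X,\nu\otimes\nu\big\rangle-\dv_\phi X_t\Big)d\mu_V\\
&=\int\big\langle e^{t\square_2}\nabla X-\nabla X_t,\nu\otimes\nu\big\rangle\,d\mu_V .
\end{split}
\end{equation}
By \eqref{comm2} the derivative of $s\mapsto e^{(t-s)\square_2}\nabla X_s$ equals
$-e^{(t-s)\square_2}\cE X_s$. Hence Lemma~\ref{lem:dom} implies
\[
\big|e^{t\square_2}\nabla X-\nabla X_t\big|
\le\int_0^te^{c(t-s)}P_{t-s}\big(ce^{cs}P_s|X|\big)\,ds=cte^{ct}P_t|X| .
\]
Inserting this in \eqref{Zt} we arrive at
\[
\int\langle Z_t,X\rangle\,dm\le cte^{ct}\int\rho_t|X|\,dm,
\]
and it remains to take $X=\psi Z_t$ with an arbitrary smooth $\psi\ge0$.
\end{proof}

\subsection{The Choi--Wang estimate without regularity assumptions}

We can now prove the main result.

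\begin{thm}\label{thm:main}
Let $M$ be a closed connected Riemannian manifold, let $\phi\in C^\infty(M)$, and assume that
$\Ric+\nabla^2\phi\ge K>0$. Let $V$ be a varifold of codimension one in $M$ which is stationary
with respect to the weight $e^{-\phi}$. Then
\begin{equation}\label{main}
\fra_V[f]\ge\frac K2\Var_Vf,\qquad f\in\dom\fra_V .
\end{equation}
Equivalently, the kernel of $-\Delta_V$ consists of the constants and
\[
\sigma(-\Delta_V)\subset\{0\}\cup[K/2,\infty).
\]
\end{thm}

\begin{proof}
It suffices to consider $f\in C^\infty(M)$. For $0<t\le t_0$ we apply
Proposition~\ref{prop:smooth} with
\[
\rho=\rho_t,\qquad S=B_t/\rho_t,\qquad b=Z_t/\rho_t .
\]
Condition \eqref{almost} is \eqref{defZ}, and according to Lemmas~\ref{lem:margin}
and~\ref{lem:drift} we may take $\theta=1-Kt$ and $\beta=cte^{ct}$. As $1-\theta^2\ge Kt$ we obtain
\begin{equation}\label{approx}
\int\big(\rho_t|\nabla f|^2-\langle B_t,\nabla f\otimes\nabla f\rangle\big)\,dm
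\ge\frac12\Big(K-\frac{c^2te^{2ct}}{K}\Big)\min_{a\in\dR}\int(f-a)^2\rho_t\,dm .
\end{equation}
For smooth $h$ and $H$ we have $P_th\to h$ and $e^{t\square_2}H\to H$ uniformly as $t\to0$. By
\eqref{reg} the left hand side of \eqref{approx} therefore tends to $\fra_V[f]$. For the same
reason $\int f^j\rho_t\,dm\to\int f^jd\mu_V$ for $j=0,1,2$, so that the minimum in \eqref{approx}
tends to $\Var_Vf$. This proves \eqref{main}. The spectral formulation follows since the constants
belong to the kernel of $-\Delta_V$.
\end{proof}

For a smooth closed embedded minimal hypersurface and $\phi=0$ Theorem~\ref{thm:main} is the result
of \cite{CW83,CS85}. In the following examples $\phi=0$, and $\lambda(V)$ denotes the largest
constant which can replace $K/2$ in \eqref{main}.

\begin{example}\label{ex:sphere}
Let $V$ be stationary of codimension one in $\dS^{n+1}\subset\dR^{n+2}$. The coordinate functions
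satisfy $\nabla^2x_i=-x_iI$, so \eqref{stat} with $X=\nabla x_i$ gives $\int x_i\,dV=0$. Thus
$\sum_i\Var_Vx_i=V(G)$, whereas $\sum_i\fra_V[x_i]=nV(G)$. Together with Theorem~\ref{thm:main}
this shows that
\[
\frac n2\le\lambda(V)\le n .
\]
\end{example}

The restriction to codimension one cannot be relaxed.

\begin{example}\label{ex:codim}
For $k\ge2$ the sphere $\dS^{n+k}$ contains two great $n$-spheres $\Sigma_1,\Sigma_2$ which meet in
a great $(n-2)$-sphere; for $n=1$ they are disjoint. Their union is stationary. A submanifold of
codimension two has zero capacity, so there are $\eta_j\in C_0^\infty(\Sigma_1\setminus\Sigma_2)$
with $\eta_j\to1$ in $H^1(\Sigma_1)$. Extend $\eta_j$ to a smooth function on $\dS^{n+k}$ which
vanishes on $\Sigma_2$. The energies of these functions on $\Sigma_1\cup\Sigma_2$ tend to zero, but
their variances tend to $\cH^n(\Sigma_1)/2$. Hence there is no Poincar\'e inequality.
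\end{example}

The last example explains the role of embeddedness in the classical theorem.

\begin{example}
Theorem~\ref{thm:main} applies to every closed immersed minimal hypersurface, the test functions
being restrictions of functions on $M$. These take equal values at points with the same image. For
arbitrary functions on the immersed manifold there is no such bound, as the finite covers of the
Clifford torus in $\dS^3$ show.
\end{example}

\section{Soap films, diffuse interfaces and self-shrinkers}\label{sec:appl}

In this section we spell out Theorem~\ref{thm:main} for the singular hypersurfaces mentioned in the
introduction, and we treat two further situations by the same method. In
Sections~\ref{ssec:films}--\ref{ssec:AC} it is assumed that Hypothesis~\ref{hyp} holds with
$\phi=0$.

\subsection{Hypersurfaces with junctions and small singular sets}\label{ssec:films}

On a rectifiable set $\Sigma$ a Lipschitz function $f$ has a tangential gradient $\nabla^\Sigma f$
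almost everywhere.

\begin{cor}\label{cor:lip}
Let $V$ be a stationary rectifiable varifold of codimension one carried by $\Sigma$. Then every
Lipschitz function $f$ on $M$ satisfies
\[
\int|\nabla^\Sigma f|^2\,dV\ge\frac K2\Var_Vf .
\]
\end{cor}

\begin{proof}
Choose $f_k\in C^\infty(M)$ with uniformly bounded gradients such that $f_k\to f$ uniformly. On
each $C^1$-hypersurface the tangential gradients of $f_k$ converge weak-$*$ in $L^\infty$ to that
of $f$. Up to a null set $\Sigma$ is covered by countably many such hypersurfaces, and $V$ is
finite. Hence $\nabla^\Sigma f_k\to\nabla^\Sigma f$ weakly in $L^2$ with respect to $V$. By Mazur's
lemma we may pass to convex combinations for which this convergence is strong, and the assertion
follows from \eqref{main}.
\end{proof}

Corollary~\ref{cor:lip} applies, for instance, to a finite union of compact minimal hypersurfaces
with piecewise smooth boundaries and positive constant multiplicities, provided that the outer
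conormals, weighted by the multiplicities, add up to zero along each junction. Stationarity is then
a consequence of the divergence theorem. In particular, soap films obeying Plateau's laws are
covered, and the bound does not depend on the number of sheets or on the way in which they divide
$M$.

If the singular set is small we obtain an intrinsic statement. It covers the min-max hypersurfaces
of \cite{P81,SS81} in all dimensions.

\begin{cor}\label{cor:minmax}
Let $n\ge2$ and let $\Sigma\subset M$ be a smooth embedded hypersurface of finite volume such that
the associated varifold is stationary in $M$ and $\cH^{n-2}(\overline\Sigma\setminus\Sigma)=0$.
Then
\[
\int_\Sigma|\nabla^\Sigma f|^2\,d\cH^n\ge\frac K2\int_\Sigma f^2\,d\cH^n
\]
holds for all $f\in H^1(\Sigma)$ with $\int_\Sigma f\,d\cH^n=0$.
\end{cor}

\begin{proof}
Every function in $C_0^\infty(\Sigma)$ is the restriction of a smooth function on $M$. By
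Theorem~\ref{thm:main} it is therefore enough to recall why $C_0^\infty(\Sigma)$ is dense in
$H^1(\Sigma)$. Cover the compact set $\overline\Sigma\setminus\Sigma$ by finitely many balls with
radii $r_i<\varepsilon$ and $\sum r_i^{n-2}<\varepsilon$. Let $\eta_i\colon M\to[0,1]$ be
$r_i^{-1}$-Lipschitz, equal to zero on the $i$-th ball and equal to one outside the concentric ball
of radius $2r_i$, and put $\eta=\min_i\eta_i$. By the monotonicity formula \cite{S83} the volume of
$\Sigma$ in a ball of radius $r$ is at most $Cr^n$, so that
\[
\int_\Sigma\big(|\nabla^\Sigma\eta|^2+(1-\eta)^2\big)\,d\cH^n\le C'\varepsilon .
\]
Hence for bounded $f\in H^1(\Sigma)$ the compactly supported functions $\eta f$ tend to $f$ in
$H^1(\Sigma)$ as $\varepsilon\to0$. Truncation and mollification complete the argument.
\end{proof}

\subsection{Pairs of hypersurfaces}

Unlike embedded hypersurfaces, stationary varifolds can be added. This leads to a spectral version
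of Frankel's intersection theorem \cite{F66}.

\begin{cor}\label{cor:frankel}
Let $V$ and $W$ be stationary varifolds of codimension one. Then
\[
\fra_V[f]\ge\frac K2\int f^2\,dV
\]
holds for all $f\in C^\infty(M)$ which vanish on $\supp W$. In particular, if $\Sigma$ is a smooth
closed embedded minimal hypersurface, then every domain in $\Sigma$ which is disjoint from
$\supp W$ has lowest Dirichlet eigenvalue at least $K/2$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:closable} we have $\fra_W[f]=0$. Theorem~\ref{thm:main} for the stationary
varifold $V+sW$, $s>0$, gives
\[
\fra_V[f]\ge\frac K2\bigg(\int f^2\,dV-\frac{1}{V(G)+sW(G)}\Big(\int f\,dV\Big)^2\bigg),
\]
and we let $s\to\infty$. For the last assertion note that each function in
$C_0^\infty(\Sigma\setminus\supp W)$ has a smooth extension which vanishes on $\supp W$.
\end{proof}

\subsection{Diffuse interfaces}\label{ssec:AC}

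Let $F(u)=(1-u^2)^2/4$, let $\varepsilon>0$, and let $u\in C^\infty(M)$ solve the Allen--Cahn
equation $\varepsilon^2\Delta u=F'(u)$. Its energy density is
\[
e=\frac\varepsilon2|\nabla u|^2+\frac1\varepsilon F(u).
\]
On a closed manifold with $\Ric\ge0$ every such solution satisfies Modica's inequality
$\varepsilon^2|\nabla u|^2\le2F(u)$; see \cite{FV11,M85}. We obtain a Poincar\'e inequality whose
constant depends neither on $\varepsilon$ nor on $u$.

\begin{cor}\label{cor:AC}
For all $f\in C^\infty(M)$ one has
\[
\int_M\big(e|\nabla f|^2-\varepsilon\langle\nabla u,\nabla f\rangle^2\big)\,d{\rm vol}
\ge\frac K2\,\min_{a\in\dR}\int_M(f-a)^2e\,d{\rm vol}.
\]
\end{cor}

\begin{proof}
Put $B=\varepsilon\nabla u\otimes\nabla u$. The equation gives $\dv B=\nabla e$, and Modica's
inequality means that $|B|\le e$. For a constant $\delta>0$ Proposition~\ref{prop:smooth} thus
applies with $\rho=e+\delta$, $S=B/\rho$ and $b=0$. Now let $\delta\to0$.
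\end{proof}

\subsection{Singular self-shrinkers}\label{ssec:gauss}

Finally we consider $M=\dR^{n+1}$ with $\phi(x)=K|x|^2/2$, so that $\Ric_\phi=K$. For $K=1/2$ the
stationary varifolds are the weak self-shrinkers of mean curvature flow, and the following theorem
extends the bound $1/4$ of \cite{BT24,DX13} from smooth embedded shrinkers to all of them.

\begin{thm}\label{thm:gauss}
Let $K>0$ and let $V$ be a varifold of codimension one in $\dR^{n+1}$ which is stationary with
respect to the weight $e^{-K|x|^2/2}$ and satisfies $\mu_V(G)<\infty$. Then the form \eqref{form}
satisfies
\[
\fra_V[f]\ge\frac K2\Var_Vf,\qquad f\in C_0^\infty(\dR^{n+1}).
\]
\end{thm}

\begin{proof}
The regularization is now explicit and preserves stationarity, but the lack of compactness requires
an additional argument. We write $D_r$ for the open ball of radius $r$ centred at the origin.

\smallskip\noindent{\bf Step I.}
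The semigroup $P_t$ is given by Mehler's formula
\[
P_th(x)=\frac1{m(\dR^{n+1})}\int h\big(e^{-Kt}x+(1-e^{-2Kt})^{1/2}y\big)\,dm(y),
\]
and we let it act componentwise on tensors. We have $\nabla P_t=e^{-Kt}P_t\nabla$ and, by duality,
$P_t\dv_\phi=e^{-Kt}\dv_\phi P_t$. Fix $t>0$ and define $\rho_t$ and $B_t$ by \eqref{reg}, with
compactly supported $h,H$ and with $e^{t\square_2}=e^{-2Kt}P_t$. The measures $\rho_tm$ and $B_tm$
are Gaussian convolutions of finite measures. Hence $\rho_t>0$ and $S=B_t/\rho_t$ are smooth, $S$
is symmetric, $\rho_tm$ is finite, and
\[
|S|\le\theta:=e^{-2Kt}<1 .
\]
For a smooth compactly supported $X$ the field $X_t=e^{-Kt}P_tX$ belongs to the Schwartz class and
satisfies $\dv_\phi X_t=P_t\dv_\phi X$ and $\nabla X_t=e^{-2Kt}P_t\nabla X$. Since $\mu_V$ is
finite, \eqref{stat} extends to $X_t$, and this gives \eqref{almost} with $\rho=\rho_t$ and $b=0$.
As in \eqref{green} it follows that on $C_0^\infty(\dR^{n+1})$ the operator $-L_S$ corresponds to
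the form
\[
\fra_t[f]=\int\big\langle(I-S)\nabla f,\nabla f\big\rangle\rho_t\,dm
\]
in $L^2(\rho_tm)$. Let $\lambda_r>0$ be the \emph{second} Dirichlet eigenvalue of $-L_S$ in $D_r$;
it is non-increasing in $r$. We claim that
\begin{equation}\label{claim}
\lambda:=\lim_{r\to\infty}\lambda_r\ge K/2 .
\end{equation}
In Steps II and III we suppose that $\lambda<K/2$ and derive a contradiction.

\smallskip\noindent{\bf Step II.}
Put $r_0=3(n/K)^{1/2}$. Let $r>r_0$ be so large that $\lambda_r<K/2$, and let $f_r$ be a
corresponding eigenfunction. For $|x|\ge r_0$ the function $w(x)=|x|$ satisfies
\[
(L_S+\lambda_r)w\le\frac{2n}{|x|}-\frac K2|x|<0 .
\]
Consequently neither $f_r/w$ nor $-f_r/w$ has a positive local maximum in $r_0<|x|<r$, and
\[
\pm f_r(x)\le\frac{|x|}{r_0}\max_{|y|=r_0}\big(\pm f_r(y)\big)_+,\qquad r_0\le|x|\le r .
\]
A second eigenfunction changes sign, so $f_r$ takes both signs in $\overline{D_{r_0}}$. We
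normalize it by $\max_{\overline{D_{r_0}}}|f_r|=1$. By interior elliptic estimates a subsequence
converges locally smoothly, as $r\to\infty$, to a function $v$ on $\dR^{n+1}$ with
\[
L_Sv+\lambda v=0\quad\text{and}\quad|v(x)|\le1+|x|/r_0 .
\]
In particular $v\in L^2(m)$. Moreover $|v|$ attains the values $0$ and $1$ in
$\overline{D_{r_0}}$, and therefore $v$ is not constant.

\smallskip\noindent{\bf Step III.}
Fix $\chi\in C_0^\infty(D_2)$ with $0\le\chi\le1$ and $\chi=1$ on $D_1$. For $r\ge1$ put
$\eta_r(x)=\chi(x/r)$ and $h_r=\eta_r^2v$. Below $C$ denotes constants which do not depend on $r$.
We have
\[
L_Sh_r+\lambda h_r=vL_S(\eta_r^2)+4\eta_r\big\langle(I-S)\nabla\eta_r,\nabla v\big\rangle ,
\]
where $L_S(\eta_r^2)$ is bounded uniformly in $r$ and vanishes in $D_r$. Thus
\begin{equation}\label{error}
\|L_Sh_r+\lambda h_r\|\le C\|v\,{\bf 1}_{\{|x|\ge r\}}\|+Cr^{-1}\|\eta_r\nabla v\| .
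\end{equation}
Integration by parts, Lemma~\ref{lem:cordes}\,(ii) and \eqref{error} imply
\[
\|\eta_r\nabla v\|^2
=-\int v\,\Delta_\phi h_r\,dm-2\int v\,\eta_r\langle\nabla\eta_r,\nabla v\rangle\,dm
\le C\|v\|\big(\|v\|+\|\eta_r\nabla v\|\big).
\]
Hence $\|\eta_r\nabla v\|$ stays bounded, and the right hand side of \eqref{error} tends to zero as
$r\to\infty$. Since $K-2\lambda>0$, Lemma~\ref{lem:cordes}\,(i) gives $\|\nabla h_r\|\to0$. But
$h_r=v$ in $D_r$, so $v$ is constant. This contradicts Step II and proves \eqref{claim}.

\smallskip\noindent{\bf Step IV.}
Let $f\in C_0^\infty(\dR^{n+1})$, $f\ne0$. For large $r$ the functions $f$ and $\eta_r$ span a
two-dimensional subspace of $C_0^\infty(D_{2r})$. By \eqref{claim} and the min-max principle there
is a unit vector $(p_r,q_r)\in\dR^2$ with
\[
\fra_t[p_rf+q_r\eta_r]\ge\frac K2\int(p_rf+q_r\eta_r)^2\rho_t\,dm .
\]
As $\rho_tm$ is finite we have $\fra_t[\eta_r]\to0$, and a limit point $(p,q)$ of $(p_r,q_r)$
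satisfies
\[
p^2\fra_t[f]\ge\frac K2\int(pf+q)^2\rho_t\,dm .
\]
This forces $p\ne0$, and we conclude that $\fra_t[f]\ge\frac K2\min_a\int(f-a)^2\rho_t\,dm$.
Finally we let $t\to0$ and use \eqref{reg} and dominated convergence.
\end{proof}

\section{Appendix: Proof of the commutator identity}

Here we verify \eqref{comm2}. Let $X$ be a smooth vector field, put $H=\nabla X$, and let $Y$ be a
tangent vector. Summation over $k$ is understood. Two applications of the Ricci identity give
\[
\begin{split}
\nabla^3_{e_k,e_k,Y}X&=\nabla^3_{e_k,Y,e_k}X+(\nabla_{e_k}R)(e_k,Y)X+R(e_k,Y)He_k,\\
\nabla^3_{e_k,Y,e_k}X&=\nabla^3_{Y,e_k,e_k}X+R(e_k,Y)He_k-HR(e_k,Y)e_k ,
\end{split}
\]
and $R(e_k,Y)e_k=-\Ric Y$. For the first order part of $\Delta_\phi$ we have
\[
(\nabla_{\nabla\phi}H)Y=\nabla_Y\big(\nabla_{\nabla\phi}X\big)-H(\nabla^2\phi)Y+R(\nabla\phi,Y)X .
\]
Combining these identities we obtain
\[
\begin{split}
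(\Delta_\phi H)Y&=\nabla_Y\Delta_\phi X+H\Ric_\phi Y+2R(e_k,Y)He_k\\
&\qquad+(\nabla_{e_k}R)(e_k,Y)X-R(\nabla\phi,Y)X .
\end{split}
\]
Furthermore,
\[
\nabla_Y\Delta_\phi X=\nabla_Y\square_1X+\Ric_\phi HY+(\nabla_Y\Ric_\phi)X .
\]
According to \eqref{defR} the three terms containing $H$ add up to $(\cR H)Y$. Therefore
\eqref{comm2} holds with
\[
(\cE X)Y=(\nabla_{e_k}R)(e_k,Y)X-R(\nabla\phi,Y)X+(\nabla_Y\Ric_\phi)X .
\]

\end{document}
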